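\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}

\def\CP{\mathbf{CP}{}^{2}}
\def\CPb{\overline{\mathbf{CP}}{}^{2}}
\def\SxS{S^2\times S^2}
\def\Z{\mathbf{Z}}
\def\R{\mathbf{R}}
\def\x{\times}
\def\bd{\partial}
\def\sm{\smallsetminus}
\def\a{\alpha}
\def\b{\beta}
\def\Lam{\Lambda}

\begin{document}

\title{A Nullhomologous Torus in $S^2\times S^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Each of $\SxS$ and $\CP\#\CPb$ contains a single nullhomologous torus on which surgeries produce infinitely many smooth structures, including an exotic symplectic one. A torus giving infinitely many smooth structures exists in every standard simply connected $4$-manifold with $b^+$ odd and nonpositive signature, provided that $c_1^2\ge0$ in the spin case.
\end{abstract}
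\maketitle

\section{Introduction}

The search for small exotic $4$-manifolds reached $\CP\#3\CPb$ and $\CP\#2\CPb$ nearly twenty years ago \cite{AP1,BK,AP2}. Such examples come from the reverse engineering of \cite{FPS}, in which the fundamental group of a symplectic model is killed by surgery on Lagrangian tori. Fintushel and Stern then found the exotic structures inside the standard manifold. They proved in \cite{FS} that surgeries on one nullhomologous torus in $\CP\#3\CPb$ give infinitely many smooth structures, and they indicated that the same holds for $\CP\#k\CPb$, $2\le k\le7$.

Signature zero has been harder. Symplectic manifolds with the cohomology ring of $\SxS$ are known \cite{Akh,FPS,LP}, and simple connectivity has been claimed for some candidates \cite{AP3,Wu}. However, Baykur has shown that the simplest models remain aspherical after torus surgery \cite{B1}. The smallest infinite families of signature zero that we know of are his, on $\#3(\SxS)$ and $\#3(\CP\#\CPb)$ \cite{B2}. Assuming an announced construction of exotic $4$-spheres, Akhmedov and Park deduce nonsymplectic exotic structures on $\SxS$ and $\CP\#\CPb$, but not infinitely many \cite{AP4}. We make no use of that announcement in proving the following theorems.

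\begin{thm}\label{one}
Let $R$ be one of the manifolds
\begin{enumerate}
\item[(a)] $m\,\CP\#\,k\,\CPb$, with $m$ odd and $k\ge m$;
\item[(b)] $j\,K3\,\#\,l\,(\SxS)$, with $j+l$ odd and $l\ge j-1$.
\end{enumerate}
Then $R$ contains a nullhomologous torus $T$, with a framed loop on it, such that every $1/n$ surgery on $T$ is homeomorphic to $R$, and infinitely many of these surgeries are pairwise nondiffeomorphic.
\end{thm}

\begin{thm}\label{two}
For $R=\SxS$ and $R=\CP\#\CPb$, the torus may be chosen so that $\pm1$ surgery gives a symplectic manifold which is homeomorphic but not diffeomorphic to $R$.
\end{thm}

Theorem~\ref{one} covers every rational surface except $\CP$. It covers every homeomorphism type of smooth simply connected $4$-manifold with $b^+$ odd and signature $\le0$, apart from the spin ones with $c_1^2<0$. It does not settle the conjecture of \cite{Pin} that every simply connected $4$-manifold with $b^+\ge1$ has infinitely many smooth structures. In particular we say nothing about $\CP$, or about manifolds with $b^+$ and $b^-$ both even.

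The new ingredient is the model. A pinwheel with three components needs interface surfaces whose self-intersections total $-3$, and in \cite{FS} this costs three blowups. We pay with one, made at a point of $T^4$ where three tori meet. Two components of the pinwheel then lie in the same $4$-torus, which gets glued to itself. There is room for this because linear symplectic tori can be disjoint without being parallel.

Blowing up one of the two intersection points of a pair of tori goes back to \cite{AP2}. The fundamental group collapses by carrying a commutation relation from one piece into another, as it does in \cite{K,BK2,B2}.

\section{Surgery on tori}

Call two surfaces in a $4$-manifold \emph{dual} if each has self-intersection $0$ and they meet transversely in one point. Let $T\subset N$ be a torus of self-intersection $0$ with meridian $\mu$, and let $\lambda$ be a nonseparating curve on $T$, pushed off by some framing. \emph{Integral surgery along $\lambda$ with coefficient $n$} reglues $T^2\x D^2$ so that $\lambda+n\mu$ bounds. If $X_n$ is the result, then $X_n$ is obtained from $X_0$ by $1/n$ surgery on the core torus with respect to the loop $\mu$. For a Lagrangian torus we use the Lagrangian framing. Then $X_{\pm1}$ is symplectic \cite{ADK}, and we call $X_1$ the \emph{Luttinger surgery} along $\lambda$.

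We write $N_\gamma$ for surgery on a circle $\gamma$, which depends on one of two framings, and $N_S$ for surgery on a sphere $S$ of self-intersection $0$. Recall that homotopic circles in a $4$-manifold are isotopic.

Let $F\subset N$ be a framed surface of genus $g$, and let $U$ be a handlebody with boundary $F$ and meridians $\gamma_1,\dots,\gamma_g$. Attaching $U\x D^2$ to $N\x I$ amounts to attaching $g$ $2$-handles and one $3$-handle. Hence:
\begin{equation}\label{compress}
\parbox{4.1in}{Replacing $F\x D^2$ by $U\x S^1$ is the same as surgering the circles $\gamma_i$ and then surgering the sphere $F^c$ obtained by compressing $F$ along them.}
\end{equation}
For $g=1$ this is the round handle description of integral surgery \cite{BS}. The framing of the circle $\lambda$ is then determined by the parity of $n$, and both framings occur.

\begin{lem}\label{dual}
\textup{(a)} If $S$ and $G$ are dual spheres, then $N_S\cong N_G$.

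\textup{(b)} If $T$ has a dual torus and $X_n$ is simply connected, then $N_\lambda\cong X_n\#(\SxS)$ for the framing determined by $n$.
\end{lem}

\begin{proof}
(a) A regular neighborhood of $S\cup G$ is a punctured $\SxS$, and either surgery turns it into a ball.

(b) By \eqref{compress}, $N_\lambda$ comes from $X_n$ by surgery on a circle. So it is the connected sum of $X_n$ and an $S^2$-bundle over $S^2$ with fiber $T^c$. If $X_n$ is odd, the two bundles give the same sum \cite{W}. If $X_n$ is even, the bundle is trivial, because the dual torus has even square and meets $T^c$ once.
\end{proof}

These statements take the place of the vanishing cycle lemma \cite[Lemma 4]{FS}. For odd $n$ that lemma holds only up to a Gluck twist: applied to a fiber of $\SxS$ with a trivial handle added, the surgery yields the twisted bundle. We shall therefore keep track of framings.

A \emph{circle sum} removes neighborhoods $S^1\x B^3$ of two circles and identifies their boundaries to a single $S^1\x S^2$, the \emph{seam}. It is the effect of attaching a $5$-dimensional $1$-handle and $2$-handle.

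\begin{lem}\label{seam}
\textup{(a)} Let $T^3=S^1_f\x S^1_e\x S^1$. In $T^3\x I$, $0$-surgery along $e$ on $S^1_f\x S^1_e\x\{pt\}\x\{\frac12\}$ produces the circle sum, along copies of $f$, of two copies of $T^2\x D^2$ in which $e$ bounds. An annulus $S^1_f\x\{pt\}\x\{pt\}\x I$ missing the torus crosses the seam in one circle.

\textup{(b)} Suppose that a torus $T$ of self-intersection $0$ crosses a seam transversely in one circle $S^1\x\{pt\}$. Then any integral surgery on $T$, along a curve meeting this circle once, has the same effect as cutting along the seam and capping with two copies of $S^1\x B^3$. Nothing changes outside a neighborhood of $T$ and the seam.
\end{lem}

\begin{proof}
(a) Surgery on a curve in a level of $T^2\x I$, with the surface framing, gives the connected sum of two solid tori. Multiply by $S^1_f$.

(b) The neighborhood is $S^1\x(S^1\x S^2\sm B^3)$, and we may choose the splitting so that the surgery curve lies in the second factor. Either operation turns that factor into $B^3$. Any two ways of gluing in $S^1\x B^3$ are equivalent \cite{LaP}.
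\end{proof}

By a basic class we mean a spin$^c$ structure with a $0$-dimensional moduli space and nonzero Seiberg-Witten invariant. A symplectic manifold with $b^+>1$ has one \cite{T}. The next lemma is the usual reverse engineering argument \cite{FPS}.

\begin{lem}\label{SW}
Suppose that $b^+(N)>1$, that $N$ has a basic class, and that $T$ has a dual torus.

\textup{(a)} For all but at most one $n$, if $b^+(X_n)>1$ then $X_n$ has a basic class.

\textup{(b)} If $\lambda$ has infinite order in $H_1(N)$ and every $X_n$ is simply connected, then the core torus of $X_0$ is nullhomologous, and the $X_n$ are all homeomorphic but represent infinitely many diffeomorphism types.
\end{lem}

\begin{proof}
Restrict the basic class to the exterior of $T$. For a filling in which $\gamma$ bounds, let $\Phi(\gamma)$ be the sum of the invariants of all extensions of this restriction. By \cite{MMS}, $\Phi(\lambda+n\mu)=\Phi(\lambda)+n\Phi(\mu)$, where a suitable chamber is used when $b^+=1$. The extensions over $N$ differ by multiples of $[T]$, and by the adjunction inequality a basic class vanishes on the dual torus. So $\Phi(\mu)$ has exactly one nonzero term. This proves (a).

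In (b), the meridian $\lambda+n\mu$ of the core torus has infinite order in the homology of the exterior, so that torus is nullhomologous. Hence $H_2(X_n)$ is carried by the exterior, and the type of the intersection form does not depend on $n$. Neither do the signature and Euler characteristic, so the $X_n$ are homeomorphic \cite{Fr}. Also $\Phi(\lambda+n\mu)$ is now a single invariant of $X_n$, and it is unbounded in $n$. The invariants of a fixed simply connected manifold are bounded; when $b^+=1$ this uses the fact that wall crossing changes them by $\pm1$.
\end{proof}

\section{Pinwheels}

Let $X$ be a closed symplectic $4$-manifold, possibly disconnected, containing three disjoint configurations $S_i\cup S_i'$, $i\in\Z/3$. Each consists of two symplectic tori meeting transversely and positively at one point, the \emph{node}. Assume that $S_i'$ and $S_{i+1}$ have equal areas and that
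\[ (S_i')^2+S_{i+1}^2=-1. \]
Each boundary component of the exterior $X^\circ$ of the configurations is the union of two \emph{faces}. These are circle bundles over punctured tori, and they meet along a \emph{corner} torus. Pick a base point on each corner. A \emph{gluing} is a base point preserving bundle isomorphism from the face of $S_i'$ to that of $S_{i+1}$ which preserves the orientation of the base and reverses that of the fiber.

The following is Symington's $3$-fold sum \cite{S,Pin}. We need it with prescribed gluings, and with two configurations in one component, so we include a proof along the lines of \cite{FMZ}.

\begin{prop}\label{pin}
After isotopies fixing the base points, any three gluings identify the three corners with a single torus. On it the three fibers, suitably oriented, have product $1$. The quotient of $X^\circ$ is a closed $4$-manifold with a symplectic form that agrees with that of $X$ away from the configurations.
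\end{prop}

\begin{proof}
Make the intersections orthogonal \cite[Lemma 2.3]{G}, and take Darboux coordinates at each node in which the tori are the axes and the base point is real and positive. By Moser's argument, the map of tori underlying the $i$th gluing may be taken to be a symplectomorphism which is the identity in the coordinate $\zeta_i$ along these axes. Use it to identify $S_i'$ and $S_{i+1}$ with one torus $\Sigma_i$, which then carries two normal bundles $\nu_i,\nu_i'$.

Give $\nu_i\oplus\nu_i'$ unitary connections that are trivial near the node, and the associated symplectic form near the zero section. Near the node this is $\mathbf{C}^3$ with coordinates $\zeta_1,\zeta_2,\zeta_3$. Identifying three copies of a small polydisk gives a symplectic $6$-manifold $\mathcal N$. By the symplectic neighborhood theorem, the union of the $\nu_i$ and $\nu_i'$ in $\mathcal N$ is a neighborhood of the configurations in $X$, with $S_i'$ and $S_{i+1}$ identified.

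Since $\nu_i\otimes\nu_i'$ has degree $-1$, the $i$th gluing is given, up to isotopy, by $\sigma_i(v\otimes v')>0$. Here $\sigma_i$ is a section of the dual bundle which vanishes only at the node and equals $\zeta_i$ near it. The functions $\sigma_i(v\otimes v')$ fit together to give $\pi:\mathcal N\to\mathbf C$, equal to $\zeta_1\zeta_2\zeta_3$ near the origin. Use the compatible almost complex structure defined by the connections. Then $\bar\bd\pi=0$ near the origin. Elsewhere $|\bar\bd\pi|=O(|v||v'|)$, while $|\bd\pi|$ is at least a constant times $|v|+|v'|$. So the nonzero level sets of $\pi$ are symplectic in a neighborhood of $\bigcup\Sigma_i$.

Let $\rho$ be a cutoff function supported in this neighborhood and equal to $1$ near $\bigcup\Sigma_i$. For small $t>0$ the set $\{\pi=t\rho\}$ is symplectic. Indeed, where $\rho=1$ it is a level set, and elsewhere it is $C^1$-close to the smooth part of $\pi^{-1}(0)$. It agrees with $X$ where $\rho=0$, so it extends to a closed symplectic manifold. Cut this manifold along $|v|=|v'|$, which near the origin means dividing it according to which $|\zeta_i|$ is least. We recover $X^\circ$ with the given gluings. The common corner is the torus $|\zeta_1|=|\zeta_2|=|\zeta_3|$ in $\{\zeta_1\zeta_2\zeta_3=t\}$. In angular coordinates its three fibers are $(0,1,-1)$, $(-1,0,1)$ and $(1,-1,0)$, whose sum is zero.
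\end{proof}

\section{The model}

There are two versions of the construction. The \emph{even} one leads to $\SxS$ and the \emph{odd} one to $\CP\#\CPb$.

\subsection*{The first $4$-torus}
Write $T^4=P\x Q$, where $P$ and $Q$ are copies of $\R^2/\Z^2$ with coordinates $(u_1,w_1)$ and $(u_2,w_2)$. The same letters denote the classes of the coordinate circles. Let $\omega=du_1du_2+dw_1dw_2$, so that $P$ and $Q$ are Lagrangian. Define circles $\a_i\subset P$ and $\b_i\subset Q$ by
\[
\begin{array}{c|ccccc}
 & i=1 & i=2 & i=3 & i=4\ (\text{even}) & i=4\ (\text{odd})\\ \hline
\a_i & w_1=0 & w_1=2u_1 & u_1=0 & w_1=2u_1+\frac12 & w_1=\frac12\\[2pt]
\b_i & w_2=0 & w_2=u_2 & u_2=0 & w_2=\frac12 & w_2=u_2+\frac12
\end{array}
\]
The tori $A_i=\a_i\x\b_i$ are symplectic. The first three pass through the origin $p$. The only other intersections are
\[ q=((\tfrac12,0),(0,0))\in A_1\cap A_2,\qquad q'=((0,\tfrac12),(0,\tfrac12))\in A_3\cap A_4, \]
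and all are transverse and positive.

At $p$ the three tori are complex lines for the compatible complex structure which takes $\bd_{u_1}$ to $\bd_{u_2}$ and $2\bd_{w_1}$ to $\bd_{w_2}$. Let $\eta=\frac12du_2dw_1$ in the even case and $\eta=dw_2du_1$ in the odd case. Alter $\eta$ by an exact form supported near $p$ so that it vanishes around $p$. Then $\int_{A_1}\eta=0$ and $\int_{A_4}\eta=-1$. For small $\epsilon>0$, blow up $(T^4,\omega+\epsilon\eta)$ at $p$, with exceptional sphere $E$ of area $\epsilon$. Call the result $Y$, and keep the names $A_i$ for the proper transforms. In $Y$ we have two disjoint configurations $A_1\cup A_2$ and $A_3\cup A_4$, with
\[ A_1^2=A_2^2=A_3^2=-1,\qquad A_4^2=0,\qquad \text{area}(A_1)=\text{area}(A_4)=1-\epsilon. \]

Let $Y^\circ$ be their exterior, with faces $\bd_1,\dots,\bd_4$. Away from $p$ we use tubes of small radius $\delta$, measured by displacement in $w$ for $A_1,A_2,A_4$ and in $u$ for $A_3$. We call the resulting framings \emph{flat}.

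\subsection*{The second $4$-torus}
In $T^2\x T^2$ take the two coordinate tori, with the areas of $A_2$ and $A_3$. Their exterior is a product $H\x K$ of punctured tori, with faces $H\x\bd K$ and $\bd H\x K$. Let $x,y$ and $a,b$ be standard simple generators of $\pi_1(H)$ and $\pi_1(K)$, based on the boundaries. Take disjoint parallels $x',x''$ of $x$, and parallels $a',b'$ of $a,b$. Then
\[ T_1=x'\x a',\qquad T_2=x''\x b' \]
are disjoint Lagrangian tori. Pushed into the interior, $y\x b$ is dual to $T_1$ and misses $T_2$, while $y\x a$ is dual to $T_2$ and misses $T_1$.

Base the peripheral group of each $T_i$ along a path in its dual, choosing the path to $T_1$ so that its projection to $H$ avoids $x''$. Cutting the duals open gives the following (cf.\ \cite[Theorem 2]{BK}). The meridian of $T_1$ is a commutator of $y^{\pm1}$ and $b^{\pm1}$, and the pushoff of $a'$ is conjugate to $a$ by a power of $b$. The meridian of $T_2$ is a commutator of $y^{\pm1}$ and $a^{\pm1}$, and the pushoff of $x''$ is conjugate to $x$ by a power of $y$. Consequently, after any integral surgeries on $T_1$ along $a'$ and on $T_2$ along $x''$,
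\begin{equation}\label{twogen}
a\in\langle y,b\rangle,\qquad x\in\langle y,a\rangle .
\end{equation}

\subsection*{The gluings}
Proposition~\ref{pin} applies with $\bd_1$ glued to $\bd_4$, $\bd_2$ to $H\x\bd K$, and $\bd_3$ to $\bd H\x K$. To specify the gluings we use the following data.
\[
\begin{array}{c|cc}
 & \text{even} & \text{odd}\\ \hline
z'\in P & (-\delta,\frac12-3\delta) & (-\delta,\frac12+\delta)\\[2pt]
\Lam^0 & \{(\frac14,0)\}\x\{0\le w_2\le\frac12\} & \{0\le w_1\le\frac12\}\x\{(\frac12,0)\}\\[2pt]
f & u_2 & u_1\\
\phi_*(u_1),\ \phi_*(u_2) & u_1+2w_1+u_2,\ \ u_2 & u_1,\ \ u_2+w_2\\
\kappa & 2w_1+u_2 & w_2
\end{array}
\]
Here $\Lam^0$ is a Lagrangian annulus which misses $A_2\cup A_3$. It has one boundary circle on $A_1$ and one on $A_4$, both in the class $f$. In both cases put
\[ z=(\tfrac12-\delta,-\delta),\quad z^*=(\tfrac25,-\tfrac1{10})\in P,\qquad z_2=(\tfrac14,\tfrac14)\in\b_2,\quad z_3=(0,\tfrac34)\in\b_3. \]
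We write $\a_i(\cdot)$ and $\b_i(\cdot)$ for the parallels of $\a_i$ and $\b_i$ through a given point.

Base the corners at $q$ and $q'$ at the points $(z,(0,0))$ and $(z',(0,\frac12))$. Each face then contains a based loop:
\[ c=z\x\b_1\subset\bd_1,\quad y=z\x\b_2\subset\bd_2,\quad b=z'\x\b_3\subset\bd_3,\quad c'=z'\x\b_4\subset\bd_4. \]

\emph{First gluing.} The arc $J=\{\frac12\le u_1\le1,\ u_2=0\}$ of $A_1$ runs from $q$ to $p$, and it misses the curves under $c$ and $\bd\Lam^0$. These two curves are parallel in the even case and cross once in the odd case, and the same is true of their counterparts on $A_4$. Choose a diffeomorphism $\phi:A_1\to A_4$ which matches the nodes, the base points and these curves, and which acts on homology as in the table. In the coordinates $u$, this can be a translation in the odd case. In the even case it can be a reparametrization of $u_1$ composed with a Dehn twist about $c$.

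Outside a disk around $J$, glue in the flat framings by $\phi$ times a reflection of the normal plane. Reflect $w_2$ in the even case and $w_1$ in the odd case. Extend over the rest of the face, which is a collar. This gluing takes $c$ to $c'$, and it joins the two ends of $\Lam^0$ to form a torus $\Lam$.

\emph{Second gluing.} Send the based loop $y\subset\bd_2$ to $y^{\pm1}\subset H$, and the homology class of $\a_2$ to $\pm x$. We remain free to rotate the fibers by a map $H\to S^1$ which has degree one on $x$ and is constant near $y\cup\bd H$. We shall use this freedom in \S\ref{standard}.

\emph{Third gluing.} Send the based loop $b\subset\bd_3$ to $b^{\pm1}\subset K$, and the flat circle $\a_3(z')\x z_3$ to $\{pt\}\x a'$.

The last two gluings exist because any two such systems of curves on a punctured torus are related by an orientation preserving diffeomorphism. Their lifts can then be matched by rotating the fibers.

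Let $V$ be $Y^\circ$ with the first gluing performed. Our model is the symplectic manifold
\[ M=V\cup(H\x K),\qquad e(M)=3+1=4. \]
Let $m_i$ be the meridian of $A_i$ for $i=1,2,3$. Up to orientation, $m_1$ is also the meridian of $A_4$, $m_2=\bd K$, and $m_3=\bd H$. If two of the $m_i$ die in a group, so does the third.

We can arrange that $\Lam$ is Lagrangian. Near the ends of $\Lam^0$ everything is linear, so there $\Lam^0$ is the product of the circle $f$ with a ray in the symplectic normal plane. In the proof of Proposition~\ref{pin}, take the bundles to be flat near $f$, with these rays as the positive real axes and with $\sigma_i=1$. Then $\{\pi=t\rho\}$ meets the Lagrangian submanifold $f\x\R\x\R$ of $\mathcal N$ in an annulus which joins the two ends.

Thus $M$ contains four disjoint Lagrangian tori, which we list with their surgery curves:
\[ (T_1,a'),\qquad (T_2,x''),\qquad (T_3=z^*\x Q,\ z^*\x\b_2),\qquad (\Lam,s). \]
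Here $s$ is a curve on $\Lam$ which crosses the glued face once. The points $z$ and $z^*$ lie in the same component of $P\sm\bigcup\a_i$, and the surgery curve of $T_3$ is freely homotopic to $y$ in the complement of the four tori. We call it $y$ as well.

Each of the four tori has a dual torus missing the other three. For $T_3$ it is $\Theta=P\x z_3$, pushed slightly off $A_3$. For $\Lam$ it is the preimage in $\bd_1$ of a curve crossing $f$ once.

The first gluing is compatible with the map $H_1(Y^\circ)\to H_1(T^4)/\kappa$. Counting crossings of the glued face as well, we get a homomorphism on $H_1(V)$, and it extends over $H\x K$. The classes $\kappa$, $w_1$, $u_1+2w_1$, $u_2+w_2$ form a basis of $H_1(T^4)$. Hence
\begin{equation}\label{H1}
\text{there is a map $H_1(M)\to\Z^4$ taking $a,x,y,s$ to a basis.}
\end{equation}

Let $N_n$ be obtained from $M$ by Luttinger surgeries on $T_2$ and $\Lam$ and the surgery with coefficient $n$ on $T_1$. Let $X_n$ be the result of Luttinger surgery on $T_3$ in $N_n$.

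\section{The fundamental group}

Let $V'$ be obtained from $V$ by doing the surgery on $\Lam$ and deleting $T_3$.

\begin{lem}\label{ab}
A quotient $\Gamma$ of $\pi_1(V')$ in which the $m_i$ die is a quotient of $\pi_1(P\sm z^*)\x\pi_1(Q)$. If $a$ also dies, then $\Gamma$ is a quotient of $H_1(T^4)/\langle w_1,\kappa\rangle$.
\end{lem}

\begin{proof}
The dual torus of $\Lam$ expresses its meridian as a commutator with $m_1$. So this meridian dies in $\Gamma$, and by the surgery relation so does $s$. Now $\pi_1(V\sm T_3)$ is generated by $s$ and $\pi_1(Y^\circ\sm T_3)$. Killing the meridians of the $A_i$ turns the latter group into $\pi_1(Y\sm T_3)=\pi_1(P\sm z^*)\x\pi_1(Q)$.

The loop $a$ is conjugate to $\a_3$, which belongs to a free basis of $\pi_1(P\sm z^*)$. Killing it therefore makes $\Gamma$ abelian, and the first gluing then imposes $\kappa=0$.
\end{proof}

\begin{prop}\label{pi}
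For every $n$, the group $\pi_1(N_n\sm T_3)$ is infinite cyclic and generated by $y$, and the meridian of $T_3$ is trivial in it. Hence $X_n$ is simply connected.
\end{prop}

\begin{proof}
Use the base point on the common corner. The tori $z\x Q$ and $z'\x Q$ lie in $Y^\circ$ and miss $T_3$ and $\Lam$. They show that $c$ commutes with $y$ and that $c'=c$ commutes with $b$. By \eqref{twogen}, $c$ commutes with $a$ and $x$ too. Thus $c$ commutes with every based loop in $\bd_2$ or $\bd_3$.

Now consider the tori
\[ D_2=\a_2(z)\x\b_1(z_2),\qquad D_3=\a_3(z')\x\b_4(z_3). \]
They miss $T_3$ and $\Lam^0$. Their only intersections with the $A_i$ are transverse, and are as follows.
\[
\begin{array}{c|cc}
 & \text{even} & \text{odd}\\ \hline
D_2 & A_3\text{ once} & A_3\text{ once},\ A_4\text{ twice}\\
D_3 & A_2\text{ once} & A_1\text{ once}
\end{array}
\]
Base $D_2$ at $(z,z_2)$, and join this point to the base point along $y$. The first factor of $D_2$ becomes a loop in $\bd_2$. The second factor is homotopic to $c$ within $z\x Q$. So the two factors commute. Likewise, basing $D_3$ at $(z',z_3)$ along $b$, its factors are a loop in $\bd_3$ and $c'$, and they commute.

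But the commutator of the factors of a punctured torus is the product of the meridians at its punctures. In the even case we conclude that $m_3=m_2=1$. In the odd case $D_3$ gives $m_1=1$, and then $D_2$ gives $m_3=1$. In either case all the $m_i$ die.

By Lemma~\ref{ab}, $y$ and $b$ are central in the image of $\pi_1(V')$, because they come from $\pi_1(Q)$. So the meridian of $T_1$ dies, and then $a$ dies. So the meridian of $T_2$ dies, and then $x$ dies. What $H\x K$ contributes is now generated by loops in $\bd V$, so the whole group is a quotient of $\pi_1(V')$. By Lemma~\ref{ab} it is a quotient of $H_1(T^4)/\langle w_1,\kappa,u_1+2w_1\rangle$, which is generated by $y$. It is infinite by \eqref{H1}. The meridian of $T_3$ is a commutator, and so is trivial.
\end{proof}

\section{$\SxS$ and $\CP\#\CPb$}\label{standard}

\begin{prop}\label{std}
For a suitable choice of the second gluing, $X_0$ is diffeomorphic to $\SxS$ in the even case and to $\CP\#\CPb$ in the odd case.
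\end{prop}

\begin{proof}
We trade torus surgeries for surgeries on circles until $X_0$ bounds a $5$-dimensional handlebody that we can recognize.

\smallskip
\emph{Step 1: the piece $H\x K$.} Let $C$ be the solid torus obtained from $K\x I$ by attaching a $2$-handle along $a'$, so that $\bd C=K\cup D^2$. Attaching the product of $H$ with this handle is a cobordism from $H\x K$ to
\[ (H\x D^2)\cup(\bd H\x C). \]
The surface $H$ is a neighborhood of $x'$ together with one $1$-handle. The part of the cobordism over the neighborhood of $x'$ performs $0$-surgery on $T_1$. The remainder is a $3$-handle, attached along a sphere $G$ which is the product of the core of the $1$-handle with $a'$, capped by two disks. The core crosses $x''$ once and $a'$ crosses $b'$ once. Thus $G$ is dual to $T_2$.

By \eqref{compress} and Lemma~\ref{dual}(a), the surgery on $T_2$ is the same as surgery on $G$ and on a circle parallel to $x$. Therefore
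\[ X_0=X'_x,\qquad X'=V''\cup(H\x D^2)\cup(\bd H\x C), \]
where $V''$ is $V$ after the surgeries on $\Lam$ and $T_3$. The rotation allowed in the second gluing extends over $H\x D^2$. It leaves $X'$ unchanged and changes the framing of $x$. So \emph{we may give $x$ whichever framing we like}.

The group $\pi_1(X')$ is a quotient of $\pi_1(V')$ in which $m_2$ and $a$ die. The dual torus $\Theta$ contains a loop homotopic to $a$, so the meridian of $T_3$ dies. Hence $y$ dies, and so does $m_3=\bd H$. By Lemma~\ref{ab}, $\pi_1(X')$ is cyclic. It is generated by $u_1=x^{\pm1}$, and $w_1$, $u_2$ and $w_2$ are trivial in it.

\smallskip
\emph{Step 2: an ordinary sum.} Attaching $H\x D^2$ to $Y^\circ$ puts $A_2$ back, and leaves the exterior of $A_1\cup A_3\cup A_4$ in $Y$. This is the union of the exterior of the same three tori in $T^4$ with $E^\circ\x D^2$, where $E^\circ$ is the annulus left in $E$. The latter piece is attached along the corner at $p$, with $\bd D^2$ going to the Hopf circle $m_1+m_3$.

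With $A_2$ restored, we may undo the first gluing over the disk around $J$, since this only separates a collar. What remains of the gluing is flat. It therefore extends over all of $A_1\subset T^4$, and we may redefine $\phi$ on the disk so that $\phi(p)=q'$. Let $M_0$ be the resulting fiber sum of $T^4$ with itself along $A_1$ and $A_4$. The twice punctured $A_3$ closes up in $M_0$ to a genus $2$ surface $F$ of self-intersection $0$. The exterior of the three tori, glued to itself, is the exterior of $F$.

The curves $m_1$ and $a_0=\a_3\x z_3$ cut $F$ into a planar surface. The two remaining pieces are $E^\circ\x D^2$ and $\bd H\x C$. In the first, a section of the normal circle bundle of $F$ over $m_1$ bounds; in the second, a section over $a_0$ bounds. Frame $F$ by extending these sections. The two pieces then form $U\x S^1$, where $U$ is the handlebody with meridians $m_1$ and $a_0$. By \eqref{compress}, $X'$ is obtained from $M_0$ by surgery on the tori $\Lam$ and $T_3$, the circles $m_1$ and $a_0$, and the sphere $F^c$.

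\smallskip
\emph{Step 3: moving the circle.} The neck of $M_0$ is $A_1\x S^1\x I$. The torus $\Lam$ crosses it in $f\x\{pt\}\x I$, and $F$ crosses it in $\{p\}\x S^1\x I$. Choose $A'=A_1\x\{pt\}\x\{\frac12\}$ disjoint from $\Lam$ and from the circle $m_1$. It is dual to $F$. Let $e\subset A'$ be a curve in the class $u_1+u_2$ which misses $F$. In both cases $e$ and $f$ form a basis of $H_1(A')$.

By Step 1, $x$ is isotopic in $X'$ to $e$. Choose the framing of $x$ which corresponds to the product framing of $e$. After surgery on $e$, the torus $A'$ compresses to a sphere dual to $F^c$, and by Lemma~\ref{dual}(a) we may surger this sphere instead of $F^c$. By \eqref{compress}, $X_0$ is obtained from $M_0$ by $0$-surgery on $A'$ along $e$, the surgeries on $\Lam$ and $T_3$, and surgery on the circles $m_1$ and $a_0$.

\smallskip
\emph{Step 4: cutting seams.} By Lemma~\ref{seam}(a), the surgery on $A'$ converts the neck into a circle sum whose seam is crossed once by $\Lam$. By Lemma~\ref{seam}(b), the surgery on $\Lam$ cuts this seam. We are left with the manifold $Z$ obtained from $T^4$ by $0$-surgery on $A_1$ along $e$ and on $A_4$ along $\phi(e)$, in the flat framings. The tori $T_3$ and $\Theta=P\x z_3$ and the circle $a_0\subset\Theta$ are undisturbed.

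View $T^4$ as a $T^3$-bundle over the $w_2$-circle in the even case, and over the $w_1$-circle in the odd case. Then $A_1$ and $A_4$ lie in the fibers over $0$ and $\frac12$. By Lemma~\ref{seam}(a), $Z$ consists of two manifolds $Z_+$ and $Z_-$ joined by two circle sums along $f$. Each $Z_\pm$ is $T^3\x I$ with its ends filled so that $e$ and $\phi(e)=e+\kappa$ bound. These two classes extend to a basis of $H_1(T^3)$, by $w_1$ in the even case and by $f=u_1$ in the odd case. So $Z_\pm\cong S^1\x S^3$, and that third class generates its fundamental group.

In the even case $T_3$ crosses the seam at $A_4$ in one circle $f$, which $y$ meets once. So the surgery on $T_3$ cuts this seam. The circle $a_0$ lies in one of the $Z_\pm$ and generates its fundamental group.

In the odd case we first make an exchange. After surgery on both circles $a_0\subset\Theta$ and $y\subset T_3$, the tori $\Theta$ and $T_3$ compress to dual spheres. By \eqref{compress} and Lemma~\ref{dual}(a), surgery on the torus $T_3$ and the circle $a_0$ is therefore the same as an integral surgery on $\Theta$ along $a_0$ together with surgery on the circle $y$. Now $\Theta$ crosses the seam at $A_4$ in one circle $f$, which $a_0$ meets once. So the surgery on $\Theta$ cuts this seam.

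\smallskip
\emph{Step 5: cancelling handles.} In both cases $X_0$ is obtained from a single circle sum of two copies of $S^1\x S^3$ by surgery on two circles. So it bounds a $5$-dimensional handlebody with one $0$-handle, two $1$-handles and three $2$-handles. One $2$-handle cancels a $1$-handle. In the even case it is the one attached along $a_0$, and in the odd case it is the one from the circle sum.

The other two $2$-handles are attached along powers of the remaining generator. The exponents are coprime, since $X_0$ is simply connected. Handle slides carry out the Euclidean algorithm, after which the last $1$-handle cancels. Only one $2$-handle is left, so $X_0$ is an $S^2$-bundle over $S^2$.

To see which bundle, we find surfaces in $M$ that miss the surgery tori. In the even case, puncture $D_2$ and $D_3$ and close them up with $H\x\{pt\}$ and $\{pt\}\x K$. Since $D_2\cap D_3=\emptyset$, we get a dual pair of surfaces, and the form is even. In the odd case, tube $E$ to a suitably oriented $D_3$ along $A_1$. The result has square $-1$, misses $A_1\cup A_4$, and meets each of $A_2$ and $A_3$ once. Closing it up with $\{pt\}\x K$ and $H\x\{pt\}$ gives a class of square $-1\pm2$, and the form is odd.
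\end{proof}

Let $N$ be the symplectic manifold obtained from $M$ by Luttinger surgeries on $T_2$, $T_3$ and $\Lam$. By \eqref{H1}, $a$ has infinite order in $H_1(N)$. Since $N$ has the Euler characteristic and signature of $X_0$, we get $b^+(N)=1+b_1(N)>1$. Lemma~\ref{SW}(b), applied to $T_1\subset N$, now proves Theorem~\ref{one} for $\SxS$ and $\CP\#\CPb$.

The manifolds $X_{\pm1}$ come from $M$ by Luttinger surgeries, and these preserve the symplectic Kodaira dimension \cite{HL}. That dimension is $-\infty$ exactly for rational and ruled manifolds, and $M$ is neither, because $b^+(M)>1$. So $X_{\pm1}$ is not a rational surface. This proves Theorem~\ref{two}.

\section{Increasing $b^+$}

Call $(W,L)$ a \emph{block} for $R$ if $W$ is closed, $L\subset W$ is a torus of self-intersection $0$, and $L$ carries curves $\lambda,\lambda'$ meeting once such that:
\begin{enumerate}
\item[1.] $\pi_1(W\sm L)$ is infinite cyclic and generated by $\lambda$, while $\lambda'$ and the meridian are trivial in it;
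\item[2.] $W_\lambda\cong R\#(\SxS)$ for a suitable framing.
\end{enumerate}
For even $n$, the pair $(N_n,T_3)$ with $\lambda=y$ is a block for $X_0$. The first condition follows from Proposition~\ref{pi}. For the second, apply Lemma~\ref{dual}(b) to $T_3$ and then to $T_1$:
\[ (N_n)_y\cong X_n\#(\SxS)\cong X_0\#(\SxS). \]
We give two ways of enlarging a block $(W,L)$ for $R$.

\subsection*{Adding a copy of $M$}
In the definition of $N_n$ and $X_n$, replace the surgery on $T_2$ by a fiber sum with $(W,L)$ which matches $x''$ with $\lambda'$ and $b'$ with $\lambda$. This kills $x$ and the meridian of $T_2$ outright, and it contributes no new generator. So the proof of Proposition~\ref{pi} still applies. The homomorphism \eqref{H1}, taken modulo $x$, extends over $W\sm L$. In particular $a$ still has infinite order when $T_1$ is left unsurgered.

We identify the new $X_0$. A fiber sum along tori is the effect of attaching $T^2\x I\x D^2$. This means taking a connected sum, surgering two circles, and then surgering a sphere made from the two tori. That sphere is dual to the sphere $G$ of Step~1, so we may surger $G$ instead. Thus $X_0$ is obtained from $X'\#W$ by surgery on circles representing $x\lambda'^{-1}$ and $b\lambda^{-1}$.

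The first circle is isotopic to $x\subset X'$. For a suitable framing, surgery on it gives $B\#W$, where $B$ is the bundle of Proposition~\ref{std}. Since $B$ is simply connected, the second circle is now isotopic to $\lambda\subset W$. The two framings can be chosen independently, by changing the identification of normal bundles in the fiber sum. So we can arrange that
\[ X_0\cong B\#R\#(\SxS). \]
As before, $(N_n,T_3)$ is a block for this manifold whenever $n$ is even.

\subsection*{Adding a $K3$ surface}
Let $C_1,C_2,C_3\subset T^3$ be disjoint circles parallel to the coordinate axes. Their exterior is that of the Borromean rings, with meridians and longitudes exchanged. Give $S^1\x T^3$ a constant symplectic form for which $L_3=S^1\x C_3$ is symplectic, and $L_1=S^1\x C_1$ and $L_2=S^1\x C_2$ are Lagrangian.

Sum along $L_3$ with a $K3$ surface, using an elliptic fiber with simply connected complement. Sum along $L_1$ with $(W,L)$, matching $C_1$ with $\lambda'$ and $S^1$ with $\lambda$. If there is no previous block, do Luttinger surgery on $L_1$ along $C_1$ instead. In the complement of $L_2$ these operations kill $S^1$, $C_1$, $C_3$ and $\pi_1(W\sm L)$, leaving an infinite cyclic group generated by $C_2$. So all integral surgeries $X_n$ on $L_2$ along $C_2$ are simply connected. A coordinate torus in $T^3$ is dual to $L_2$.

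The $0$-surgery fills in one Borromean ring. It leaves the exterior of an unlink, which is a connected sum of two solid tori in which the meridians of $C_1$ and $C_3$ bound. With no previous block, $X_0$ is therefore $K3$. Otherwise it is the circle sum of $K3$ and $W$ along a trivial circle and $\lambda$. For a suitable framing of the sum along $L_1$,
\[ X_0\cong K3\#W_\lambda\cong K3\#R\#(\SxS). \]
By Lemma~\ref{dual}(b), leaving $L_2$ unsurgered gives a block for $X_0$.

\begin{proof}[Proof of Theorem~\ref{one}]
Form a chain of $j$ stages of $K3$ type followed by $i$ copies of $M$, where $i+j\ge1$. With even copies of $M$, the final $X_0$ is
\[ j\,K3\,\#\,(2i+j-1)(\SxS). \]
These are the manifolds in (b). With $j=0$ and odd copies of $M$, it is $(2i-1)(\CP\#\CPb)$ by \cite{W}. Blowing up away from all the tori gives the rest of (a).

It remains to supply the basic class required by Lemma~\ref{SW}(b). If all copies of $T_1$ are left unsurgered, the chain is symplectic. To see this, do the Luttinger surgeries first. The Lagrangian tori to be summed are linearly independent in homology, so they become symplectic after a perturbation \cite[Lemma 1.6]{G}, and we rescale the stages to match their areas.

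The framings of the sums matter only modulo $2$, so there are finitely many chains to consider. Each copy of $T_1$ keeps its dual torus. All the manifolds involved have $b^+>1$: each stage adds at least $4$ to $e+\text{sign}$, and a single stage has $b_1\ge1$.

Apply Lemma~\ref{SW}(a) successively to the copies of $T_1$ other than the last. We obtain even coefficients for which a basic class survives in every one of these finitely many chains. With the coefficients fixed, choose the framings stage by stage so that $X_0$ is as stated. Lemma~\ref{SW}(b), applied to the last $T_1$ (or to the last $L_2$ if $i=0$), completes the proof.
\end{proof}

\end{document}
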